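# Hamilton decompositions of bipartite Kneser graphs and Kneser graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mütze and Su proved that the bipartite Kneser graph $H(n,k)$ has a Hamilton cycle for all $k\ge1$ and $n\ge 2k+1$. We show that, with at most finitely many exceptions, all edges of $H(n,k)$ can be partitioned into Hamilton cycles, together with one perfect matching if the degree is odd. We prove the same for the Kneser graph $K(n,k)$. The result includes the sparsest cases, the middle levels graph $H(2k+1,k)$ and the odd graph $K(2k+1,k)$, for all large $k$.

## 1. Introduction

A $d$-regular graph has at most $\lfloor d/2\rfloor$ edge-disjoint Hamilton cycles. If it has that many, we say that it has a *Hamilton decomposition*. The remaining edges then form a perfect matching if $d$ is odd, and there are none if $d$ is even.

### 1.1 Hamilton decompositions of (bipartite) Kneser graphs

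Let $k\ge1$ and $n\ge 2k+1$. The *Kneser graph* $K(n,k)$ joins two $k$-subsets of $[n]$ if they are disjoint. The *bipartite Kneser graph* $H(n,k)$ joins a $k$-subset of $[n]$ to every $(n-k)$-subset containing it. Both are regular of degree $d=\binom{n-k}{k}$. The strongest statements one can hope for about edge-disjoint Hamilton cycles in these graphs are the following.

**Conjecture 1.** Every graph $H(n,k)$ has a Hamilton decomposition.

**Conjecture 2.** Every graph $K(n,k)$ other than the Petersen graph $K(5,2)$ has a Hamilton decomposition.

For the odd graphs $K(2k+1,k)$, Conjecture 2 goes back to Meredith and Lloyd [ML73] and Biggs [Big79].

### 1.2 Known results

The existence of one Hamilton cycle is settled. Starting from the middle levels theorem [Müt16], Mütze and Su proved the following.

**Theorem 3** ([MS17]). Every graph $H(n,k)$ has a Hamilton cycle.

Gregor, Merino and Mütze [GMM23] showed that $H(2k+1,k)$ is Hamilton-laceable for $k\ge2$. Odd graphs were handled in [MNW21], and then all Kneser graphs.

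**Theorem 4** ([MMN25]). Every graph $K(n,k)$ other than $K(5,2)$ has a Hamilton cycle.

Much less is known about many cycles. The theorem of Kühn and Osthus [KO13] on robust expanders applies only when the degree is linear in the number of vertices. Closest to our work is a consequence of the recent results of Bradač and Janzer on sublinear expanders, which also have a bipartite version.

**Theorem 5** ([BJ26]). If $s$ is at least a sufficiently large constant, then $K(2k+s,k)$ has $\Omega(d^{1-1/s})$ edge-disjoint Hamilton cycles.

Their method needs the degree to exceed a large power of the logarithm of the number of vertices. For $s=1$ the degree is only logarithmic. To our knowledge, even two edge-disjoint Hamilton cycles were not known in that case for general $k$.

## 2. Our results

We prove both conjectures for all but finitely many pairs $(n,k)$.

**Theorem 6.** There is an $n_0$ such that $H(n,k)$ has a Hamilton decomposition whenever $n\ge n_0$ and $1\le k<n/2$.

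**Theorem 7.** There is an $n_0$ such that $K(n,k)$ has a Hamilton decomposition whenever $n\ge n_0$ and $1\le k<n/2$.

In particular, for $n\ge n_0$ every Kneser graph of even order has a 1-factorization. The constant $n_0$ is very large, and we do not settle the cases $n<n_0$. The proof does not use Theorems 3–5.

Several ideas are borrowed. Joining cycles along 6-cycles is taken from the proofs of the middle levels theorem [GMN18, Müt24]. Reserving a structure that works for every completion follows the absorbing approach of [KO13]. Random layers are a standard way to produce linear forests; see [BJ26] and the references there. Lemma 17 combines cut counting in the spirit of Karger [Kar99] with a fingerprint argument of the kind used for graph containers [KW82].

## 3. Key lemma and proof of theorems

Let $F,F'$ be edge-disjoint 2-factors. A *switch for $F$ with partner $F'$* consists of a 6-cycle $(v_1,\dots,v_6)$, two disjoint paths
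$$X_1=(v_1,v_2,\dots,v_4,v_3),\qquad X_2=(v_5,v_6)$$
in $F$, and a path
$$X_3=(v_1,v_6,\dots,v_3,v_2,\dots,v_5,v_4)$$
in $F'$. The dots stand for further paths. Thus the edges of the 6-cycle lie alternately in $F$ and $F'$. To *flip* the switch is to exchange these six edges between $F$ and $F'$.

**Lemma 8.** Let $n$ be large and $G\in\{H(n,k),K(n,k)\}$. Then $G$ has $\lfloor d/2\rfloor$ edge-disjoint 2-factors $F_i$ and a family of pairwise edge-disjoint switches such that the following graph is connected for every $i$. Its nodes are the cycles of $F_i$, and every switch for $F_i$ gives an edge between the cycles containing $X_1$ and $X_2$.

*Proof of Theorems 6 and 7.* A flip replaces $X_3$ by $(v_1,v_2,\dots,v_5,v_6,\dots,v_3,v_4)$, which has the same ends and the same vertices. So it does not change the vertex sets of the cycles of the partner. If $X_1$ and $X_2$ lie on different cycles of $F$, the flip merges these two cycles. It leaves all other switches intact.

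For each $i$ take a spanning tree of the graph in Lemma 8, and flip the corresponding switches one after another. Every $F_i$ becomes a Hamilton cycle. ∎

## 4. Auxiliary lemmas

Put $s=n-2k$, $N=\binom nk$ and $\varphi=s/(2(k+s))$. Note that $d\ge k+s>n/2$. We view $H(n,k)$ as the bipartite double cover of $K(n,k)$. Then $\Gamma=S_n$ or $\Gamma=S_n\times\mathbb Z_2$ acts transitively on the *arcs* (directed edges) of $G$.

We assume throughout that $n$ is large. The letter $C$ denotes absolute constants, and $\kappa$ denotes quantities bounded by $(\log d)^{O(1)}$. Both may change from line to line. A quantity is *negligible* if it is $O(d^{-c'})$ for a constant $c'>0$.

### 4.1 Avoiding bad events

**Lemma 9.** Consider independent random variables and bad events, each with an integer size $t\ge1$. Suppose that an event of size $t$ has probability at most $e^{-t\log^3d}$ and depends on at most $te^{C\log^2d}$ variables. Suppose also that each variable occurs in at most $e^{Ct\log^2d}$ events of size $t$. Then all bad events can be avoided.

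*Proof.* Apply the asymmetric local lemma with weights $e^{-t\log^3d/2}$. The weights of the events involving one variable sum to at most $e^{-\log^3d/3}$, which gives the required inequality. ∎

Most of our events have size 1. There are $d^{O(1)}$ of them per vertex, each determined by the choices within distance $O(\log d)$ of that vertex. We bound their probabilities by Chernoff's or McDiarmid's inequality. The latter allows a deviation of $(\sum c_i^2)^{1/2}\log^2d$ for a function with bounded differences $c_i$. The words *we arrange* refer to one application of Lemma 9 to all requirements on the current random experiment.

### 4.2 Random paths

**Lemma 10.** For every $\ell$ there are $C_\ell$ and $c>0$ with the following property. Let $x,y$ be joined by a walk of length $j\le\ell$, where $x\ne y$ if $j$ is even. Then there is a random $x$–$y$ path (a cycle if $x=y$) whose length lies in $[2,C_\ell]$ and has the parity of $j$, and which contains any given inner vertex with probability at most $d^{-c}$. Its distribution is $\Gamma$-equivariant.

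*Proof.* Let $j$ be even. As paths lift to the double cover, we may assume $G=K(n,k)$. Put $O=[n]\setminus(x\cup y)$. We have $|O|\ge s$ and $|O|\ge k+s-\ell s$, so $|O|\ge (k+s)/(\ell+1)$.

Let $\mu=\min(k,s)$ and $i=\lceil\mu/(4\ell+4)\rceil$. If $i=1$, then $d\le(k+s)^{4\ell+4}$. If $i\ge2$, then $|O|/i\ge2(k+s)/\mu$, while $d\le(e(k+s)/\mu)^\mu$. In both cases $|O|\ge2i$ and $\binom{|O|}{i}\ge d^{\Omega(1)}$.

Fix an $i$-set $I\subseteq O$. Go from $x$ to $y$ through boundedly many $k$-sets that contain $I$ and lie in $x\cup y\cup I$, using at least one such set and exchanging at most $s$ elements at a time. Between consecutive sets insert a common neighbor with at least $i$ elements in $O\setminus I$. The inserted sets avoid $I$, so shortening this walk to a path preserves its parity.

Every inner vertex $A$ satisfies $i\le|A\cap O|\le|O|-i$. Its orbit under the stabilizer of $(x,y)$ therefore has size $d^{\Omega(1)}$. Fix such a path for one pair in each $\Gamma$-orbit, and move it to $(x,y)$ by a uniformly random element of $\Gamma$ that does so.

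For odd $j$, step to a random neighbor $x'\ne y$ of $x$. Then take the even $x'$–$y$ path, conditioned on not having $x$ as an inner vertex. ∎

Put $h=d^{-5}$ if $s\le k/10^4$, and $h=1/d$ otherwise. In both cases $h\le C\varphi^2/d$.

**Lemma 11.** There is a random $\sigma\in S_n$, whose distribution is invariant under conjugation and inversion, and an equivariant event "$\sigma$ *moves* $v$" that implies $\sigma v\ne v$, such that:

1. $v$ and $\sigma v$ are joined by a walk of bounded even length;
2. $\sigma$ moves $v$ with probability at least $0.99$;
3. $\Pr(\sigma\text{ moves }v,\ \sigma v=u)\le h$, and for arcs $e,f$ we have $\Pr(\sigma\text{ moves both ends of }e,\ \sigma e=f)\le d^{-2}$.

*Proof.* If $s>k/10^4$, take $\sigma$ uniform, and let "moves" mean $\sigma v\ne v$.

Otherwise let $\sigma$ be a product of $1000s$ disjoint random transpositions, and say that it moves $A$ if $|\sigma A\setminus A|\ge10s$. Chosen one by one, each transposition has exactly one element in $A$ with probability at least $1/18$. So Chernoff's bound gives (2). Given $|\sigma A\setminus A|\ge 10s$ and its exact value, $\sigma A$ is uniform among at least $\binom{k}{10s}\ge(3k/s)^{5s}\ge d^5$ sets. This gives (3).

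In both cases $|\sigma A\setminus A|=O(s)$, which gives (1). ∎

Let $\tau$ be a product of $\lceil2\log d\rceil$ independent copies of $\sigma$. Define symmetric stochastic matrices on vertices and on arcs by
$$Q(u,v)=\Pr(\tau u=v),\qquad T(e,f)=\Pr(\tau e=f).$$
By distinguishing whether some factor of $\tau$ moves the current vertex or arc, we get
$$Q\le 3h\log d,\qquad T\le3d^{-2}\log d.$$

An edge set $X$ is *$\theta$-thin* if every vertex has at most $\theta d$ neighbors in $V(X)$, and $\Pr(\tau f\in X)\le\theta/d$ for every edge $f$. Summing over the edges at a vertex gives
$$\Pr(\tau f\text{ has an end in }V(X))\le2\theta. \tag{1}$$

A *probe* is one of the following random subgraphs.

- A uniformly random edge at a given vertex.
- The path of Lemma 10 for $j=3$.
- A *hexagon near $v$*: choose a uniform neighbor $v_1$ of $v$, and then a uniform 6-cycle $(v_1,\dots,v_6)$. Such cycles exist, since $K(n,k)$ contains $K(2k+1,k)$, and $K(n,1)$ is complete.
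- A *detour* of a given $x$–$y$ path $W$ with at most seven edges. Choose $\sigma$, and follow a path of Lemma 10 from $x$ to $\sigma x$, then $\sigma W$, and then a path of Lemma 10 from $\sigma y$ to $y$. The first and last pieces are the *legs*, and have even length. The detour fails unless $\sigma$ moves all vertices of $W$ and the result is a path.

A detour succeeds with probability at least $1/2$, and its length has the same parity as that of $W$. All vertices of a probe other than its given ends are called *inner*. There is an absolute constant $0<c\le1/2$ such that any given vertex is an inner vertex of a probe with probability at most $Cd^{-c}$.

For edges $e,f$, let $\Lambda(e,f)$ be the sum of two terms. The first is $\Pr(\sigma$ moves both ends of $e$, $\sigma e=f)$. The second is the expected number of occurrences of $f$ in the following list, summed over both ends $v$ of $e$:

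- the edges of a hexagon near $v$;
- the images under $\sigma$ of these edges and of $vv_1$, whenever both ends are moved;
- the edges of legs from each moved $v_i$ to $\sigma v_i$.

By edge-transitivity, $\Lambda$ has bounded row and column sums. Moreover,
$$\Lambda\le Cd^{-2}. \tag{2}$$
For the images under $\sigma$ this is Lemma 11. The other edges are generated equivariantly from $v_1$. So their probabilities, summed over all possible $v_1\in V(G)$, total $O(1/d)$, and each choice of $v_1$ has probability at most $1/d$.

**Lemma 12.** In $H(n,k)$, every set $S$ of at most $N$ vertices is left by at least $\varphi d|S|$ edges. The 16-step transition probabilities of simple random walk are at most $Cd^{-1/4}\varphi^2/\log N$.

*Proof.* The second largest eigenvalue of $H(n,k)$ is $dk/(k+s)$, by the known spectrum of Kneser graphs [GR01]. This gives the first claim.

If $k\le3$, then $\varphi=\Omega(1)$ and $\log N=O(\log d)$. If $k,s\ge4$, then $d=\Omega(n^4)$. In both cases the trivial bound $1/d$ suffices.

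Let $s\le3$. The largest 16-step probability is the return probability. With probability $1-O(1/n)$, a double step of a walk started at $A_0$ increases $|A\setminus A_0|$ by $s$, and it never decreases it by more than $s$. A return after eight double steps needs four exceptional ones, so it has probability $O(n^{-4})$. This suffices, as $d\le n^3$. ∎

### 4.3 Correcting degrees

The *split graph* $\hat G$ has two *copies* $v^+,v^-$ of every vertex, and an edge $u^+v^-$ for every arc $u\to v$. We identify arcs with these edges. The graph $\hat G$ has one or two components, each isomorphic to $H(n,k)$. A perfect matching of $\hat G$ inside an orientation of $G$ is a 2-factor of $G$. We let $Q$ act on copies.

For a function $y$ on arcs, $\deg y$ is its vector of weighted degrees in $\hat G$. A vector $z$ on copies is *balanced* if in each component it has the same sum on both sides. For such $z$ put
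$$\|z\|=\min\{\|y\|_\infty:\deg y=z\}.$$
Write $\nabla f(u^+v^-)=f(u^+)-f(v^-)$ and $\langle z,f\rangle=\sum_v (z(v^+)f(v^+)-z(v^-)f(v^-))$. Then $\langle\deg y,f\rangle=\sum_ey(e)\nabla f(e)$.

We use two standard facts about flows.

- We have $z=\deg y$ for some $y$ supported on $F$ with $\|y\|_\infty\le\eta$ if and only if $|\langle z,f\rangle|\le\eta\sum_{e\in F}|\nabla f(e)|$ for all $0/1$-valued $f$.
- A $[0,1]$-valued $y$ with integer degrees can be rounded to a $0/1$-valued function with the same degrees, keeping its integer entries.

**Lemma 13.** For balanced $z$ and arbitrary $y$,
$$\|z\|\le \frac{C\log d}{d}\|z\|_\infty+\|Ty\|_\infty+\frac{\|Q(z-\deg y)\|_\infty}{\varphi d}.$$

*Proof.* Let $f$ be $0/1$-valued and supported in one component. Since $\nabla Qf=T\nabla f$,
$$\langle z,f\rangle=\langle z,f-Qf\rangle+\sum_e(Ty)(e)\nabla f(e)+\langle Q(z-\deg y),f\rangle.$$
Join every copy $v$ in the component to $\tau v$ by a uniformly random shortest path. By edge-transitivity each edge is used $O(\log d/d)$ times in expectation. Hence $\|f-Qf\|_1\le C\|\nabla f\|_1\log d/d$.

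The vector in the last term is balanced, so there we may replace $f$ by its complement in the component. By Lemma 12, one of the two has at most $\|\nabla f\|_1/(\varphi d)$ nonzero entries. ∎

Our random experiments give independent values to edges or arcs, and they give values to vertices either independently or *in clusters*. For the latter, fix $B=(1+o(1))d^{c/10}$ with the divisibility needed below. Partition $V(G)$, or each side if $G$ is bipartite, into clusters of size $B$ and fewer than $B$ *exceptional* vertices. In each cluster a fixed multiset of values is arranged uniformly at random. Exceptional vertices get fixed values. The values of boundedly many non-exceptional vertices are then within total variation distance $O(1/B)$ of being independent.

Suppose that for every outcome of a probe we prescribe values for its edges and inner vertices. The total probability of the outcomes that meet their prescription is a function of the values, with $\sum c_i^2\le CBd^{-c}$. Outcomes with an exceptional inner vertex have negligible probability. Hence:

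$(*)$ *For up to $\kappa$ prescriptions per probe, we can arrange that this total probability differs negligibly from its expectation under independent values.*

**Lemma 14.** Let $y(e)$ depend only on the values of $e$ and its ends, with $|y|\le\kappa$. Let $b(v)$ depend only on the value of the vertex underlying the copy $v$, with $|b|\le\kappa d$. Suppose that $z=b-\deg y$ is always balanced, and that

1. $\mathbb E[z(v)\mid\text{value of }v]/d$ is negligible for every copy $v$;
2. $\|\mathbb Ez-z_0\|_1\le\kappa Bd$ for some $z_0$ with $\|z_0\|$ negligible.

Then we can arrange that $\|z\|$ is negligible.

*Proof.* Condition on the cluster of $v$, which shifts the mean in (1) by at most $\kappa B$. Then $z(v)$ has $\sum c_i^2\le\kappa Bd$. So we arrange that $\|z\|_\infty/d$ is negligible.

For an entry of $Qz$, the effects of changing single values are at most $\kappa dh$ each, and they sum to at most $\kappa d$. Thus $\sum c_i^2\le\kappa Bd^2h$, and we arrange
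$$\|Q(z-z_0)\|_\infty\le\kappa d\sqrt{Bh}+\kappa Bdh.$$
As $h\le C\varphi^2/d$, this is a negligible multiple of $\varphi d$. Apply Lemma 13 with a function of negligible maximum norm whose degree vector is $z_0$. ∎

Let $U$ be a set of copies and $F$ a set of arcs inside $U$. We call $F$ *$\kappa$-linked on $U$ with hubs $Z\subseteq U$* if the following two conditions hold.

- Every copy in $U$ has at least $d/\kappa$ $F$-neighbors in $Z$. Every other copy in a component meeting $U$ has at least $d/\kappa$ neighbors in $Z$.
- Whenever $x^+,y^-\in Z$ are joined by a walk of length 3, the path of Lemma 10, lifted to an $x^+$–$y^-$ path of $\hat G$, lies in $F[Z]$ with probability at least $1/\kappa$.

We say *linked* if the value of $\kappa$ is unimportant. Both conditions are statements about probes. So by $(*)$, if each arc of a $\kappa$-linked set is kept independently with probability at least $p\ge1/\kappa$, we can arrange that the kept arcs are $C\kappa p^{-C}$-linked.

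**Lemma 15.** Let $F$ be $\kappa$-linked on $U$. Every $f:U\to[0,1]$ extends to a function $\tilde f$ on all copies, with values in $[0,1]$, such that $\|\nabla\tilde f\|_1\le C\kappa^3\sum_{e\in F}|\nabla f(e)|$. Consequently, every balanced $z$ supported on $U$ equals $\deg y$ for some $y$ supported on $F$ with $\|y\|_\infty\le C\kappa^3\|z\|$.

*Proof.* Ignore components that miss $U$. Let $g(v)$ be the average of $f$ over the neighbors of $v$ named in the first condition, and put $\tilde f=g$ outside $U$. Then
$$\|\nabla\tilde f\|_1\le d\sum_{v\in U}|f(v)-g(v)|+\|\nabla g\|_1\le2\kappa\sum_{F}|\nabla f|+\frac{\kappa^2}{d^2}\sum|f(x^+)-f(y^-)|,$$
where the last sum runs over walks of length 3 between hubs.

Each term of that sum is at most $\kappa$ times the expected sum of $|\nabla f|$ over the $F$-edges of the random path. Summed over all walks of length 3, the random paths use each arc $O(d^2)$ times in expectation, by transitivity. This proves the first claim. The second follows from $|\langle z,f\rangle|=|\langle z,\tilde f\rangle|\le\|z\|\,\|\nabla\tilde f\|_1$. ∎

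**Lemma 16.** There is a constant $C_0$ with the following property. Let $E$ be a set of arcs, let $\kappa\ge\max(m,\log d)$, and let $x_1,\dots,x_m:E\to[0,1]$ sum to 1. Let $b_1,\dots,b_m$ be integer vectors that sum to $\deg 1_E$. Suppose that for each $j<m$ there is a set $U_j$ of copies such that:

- $z_j=b_j-\deg x_j$ is supported on $U_j$, and $\|z_j\|\le\kappa^{-C_0}$;
- all arcs with $0<x_j<1$ lie inside $U_j$;
- $x_j,x_m\ge1/\kappa$ on a set $F_j$ that is $\kappa$-linked on $U_j$.

Then $E$ has a partition into sets $E_j\subseteq\operatorname{supp}x_j$ with $\deg1_{E_j}=b_j$. We may also require the following.

1. For polylogarithmically many given $\kappa'$-linked sets $F$ with $x_j\ge1/\kappa'$ on $F$, where $2\le\kappa'\le(\log d)^{O(1)}$, the set $F\cap E_j$ is $(\kappa')^C$-linked.
2. For one given $\xi:E\to[0,1]$, we have $\|\deg(\xi(1_{E_m}-x_m))\|\le1/\kappa$.

*Proof.* Put $\theta=\kappa^{-4}$, and give each arc $e$ one of the following states, independently of other arcs.

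- For $j<m$, it is *$j$-open* with probability $\theta1_{F_j}(e)$.
- For $j<m$, it is assigned to $j$ with probability $x_j(e)-\theta1_{F_j}(e)/2$.
- With the remaining probability it is assigned to $m$.

Let $x_j'=1$ on the arcs assigned to $j$, and split each $j$-open arc equally between $x_j'$ and $x_m'$. Then $\mathbb Ex_j'=x_j$. Each arc is assigned to $j$ with probability at least $x_j/2$, so $(*)$ gives (1).

By Lemma 14 and $(*)$, we arrange that $\|\deg(x_j'-x_j)\|$ is negligible and that the $j$-open arcs are $\kappa^C$-linked on $U_j$. If $C_0$ is large, Lemma 15 corrects the degrees of $x_j'$ to $b_j$ by changing $j$-open arcs by at most $1/2$. Rounding gives $E_j$ for $j<m$, and $E_m$ is the rest.

For (2), we arrange by Lemma 14 that $\|\deg(\xi(x_m'-x_m))\|$ is negligible. The function $\xi(1_{E_m}-x'_m)$ is supported on open arcs. By Chernoff's bound we arrange that there are at most $2m\theta d$ open arcs at each copy and that $T1_{\rm open}\le2m\theta$. Lemma 13 now gives (2). ∎

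### 4.4 Counting cuts

The next lemma replaces a union bound, which is unavailable when $d$ is of order $\log N$. It is essential that the exponent does not depend on $\kappa$.

**Lemma 17.** Let $U$ lie in one component of $\hat G$. Let $0\le w\le\kappa/d$ be a weighting of the arcs inside $U$, with degrees in $[1/3,1]$ and with $w\ge1/(\kappa d)$ on a set linked on $U$. For nonempty $S\subseteq U$ with $|S|\le|U|/2$, let $\partial S$ be the weight of the edges leaving $S$. Then $\partial S\ge1/200$ and $|S|\le d^2\partial S$. For every integer $t\ge1$, at most $d^{Ct}$ such sets are connected in $\hat G$, contain a given copy $v$, and satisfy $\partial S\le t$.

*Proof.* Let $f=1_S$. Apply Lemma 12 to the level sets of the extension in Lemma 15. This gives $\partial S\ge\varphi|S|/\kappa_1$ for a polylogarithmic $\kappa_1\ge1$, and hence $|S|\le d^2\partial S$.

Let $P$ be the transition matrix of the random walk with weights $w$, and let $h'$ be the largest entry of $P^{16}$. Entrywise, $P$ is at most $3\kappa$ times the transition matrix of simple random walk. So Lemma 12 gives $h'\le\varphi^2/(\kappa_1^2\log N)$. Since $P$ contracts the degree-weighted $\ell_1$-norm,
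$$\|f-P^{16}f\|_1\le96\,\partial S.$$
If $|S|\le1/(2h')$, the left side is at least $|S|/2$. Otherwise $\partial S\ge\varphi/(2h'\kappa_1)\ge1$. In both cases $\partial S\ge1/200$.

Now let $\partial S\le t$. Put each element of $S$ into a set $I$ independently with probability $p=h'\kappa_1/\varphi$. Let $g=P^{16}1_I/p$ and $S'=\{g\ge1/2\}$. Then
$$\mathbb E|I|\le t/\log N,\qquad\sum_u\operatorname{Var}g(u)\le3h'|S|/p\le3t.$$
Therefore
$$\mathbb E|S\triangle S'|\le4\|f-P^{16}f\|_1+16\sum_u\operatorname{Var}g(u)\le Ct.$$
So some $I$ has $|I|\le3t/\log N$ and $|S\triangle S'|\le Ct$. There are $e^{O(t)}$ sets $I$ of this size, and $I$ determines $S'$.

We have $|S'|\le2d^2t$, so there are $d^{O(t)}$ choices for $S'\setminus S$. Each component of $S\setminus S'$ contains $v$ or a neighbor of $S'$. There are $d^{O(t)}$ ways to choose one such copy per component, and $d^{O(t)}$ ways to grow a forest with at most $Ct$ vertices from them. ∎

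Consequently, Lemma 9 admits a bad event for each connected $S$ as above, provided that it depends only on the edges leaving $S$ and has probability at most $e^{-\partial S\log^4d/2}$. Its size is $\lceil\partial S\rceil$. We may do this for $O(d)$ weightings at once.

### 4.5 Destroying directed cycles

Given a set $U$ of copies, call a vertex *full* if both its copies lie in $U$. The copies in $U$ of all other vertices are *loose*.

**Lemma 18.** Let $x\ge0$ be a weighting of the arcs inside $U$ with all degrees 1. Suppose that every copy has weight at least $\gamma>0$ to loose copies. Put $L=\lceil2/\gamma\rceil$, and give the full vertices independent uniform labels from $[L]$. There are multipliers $\lambda(e)\in[0,2L]$, each determined by the labels at the ends of $e$, such that:

1. $\mathbb E\lambda(e)=1$, and $\deg(\lambda x)(v)$ has expectation 1 even conditional on the label of $v$;
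2. $\lambda\ge1/2$ on arcs with a loose end;
3. the arcs between full vertices with $\lambda>0$ contain no directed cycle.

*Proof.* For an arc between full vertices, put $\lambda=L^2/(L-1)$ if the label increases by one along it, and $\lambda=0$ otherwise. Put $\lambda=1$ between loose copies.

For full $u$, let $\gamma_u$ be the weight from $u^+$ to loose copies. On these arcs put
$$\lambda=\frac1{\gamma_u}\ \text{ if $u$ has label $L$},\qquad\lambda=\frac{L\gamma_u-1}{(L-1)\gamma_u}\ \text{ otherwise}.$$
Treat $u^-$ in the same way, with label 1 in place of $L$. If $u$ has a label below $L$, the expected degree of $u^+$ is
$$\frac{(1-\gamma_u)L}{L-1}+\frac{L\gamma_u-1}{L-1}=1.$$
The remaining claims follow directly from the definitions. ∎

## 5. Proof of Lemma 8

We call the indices of the 2-factors *colors*, and we divide the colors into groups. Each group gets a sparse set of copies, its *wall*. In parts (c)–(e) we construct the 2-factors inside the walls, together with all switches. In parts (f) and (g) we distribute all remaining arcs so that every cycle meets the switching structure of its color.

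Put
$$d'=\lfloor d/2\rfloor,\qquad q=\lceil\log^4d\rceil,\qquad M=q^2,\qquad\varepsilon=M^{-C_1},\qquad\theta=\varepsilon M,$$
where $C_1$ is a large integer constant. In bounds written as $M^C$, the exponent does not depend on $C_1$.

### Part (a): orienting the graph

Give every edge a uniformly random direction and a uniformly random mark from $\{1,2,3\}$. Weight the resulting arcs of marks 1, 2, 3 by $1,\frac12,0$. The expected degree of each copy is $d/4$.

By Lemma 14 and $(*)$, we arrange that the degree vector differs from the constant $\lfloor d/4\rfloor$ by a vector of negligible norm, and that the arcs of mark 2 are linked on all copies. Lemma 15 and rounding give a regular digraph $D_0$ that contains all arcs of mark 1 and none of mark 3.

If $d$ is odd, then $|V(G)|$ is even, and in the same experiment we split $V(G)$ into halves $V',V''$. For $H(n,k)$ these are the two sides. For $K(n,k)$ we halve each cluster at random and halve the exceptional vertices arbitrarily.

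Let $U=\{v^+:v\in V'\}\cup\{v^-:v\in V''\}$. Apply Lemma 14 to the indicator of the arcs of mark 3 inside $U$, with $b=(d/6)1_U$ or $b=(d/12)1_U$, respectively. Condition (2) holds because clusters change the expected weight of an arc without exceptional ends only by $O(1/B)$. These arcs are linked on $U$ by $(*)$. Lemma 15 gives a fractional perfect matching on them, and hence a perfect matching of $G$ with edges of mark 3. Delete it.

The edges outside $D_0$ now form a graph with even degrees. Orient it in an Eulerian way, and let $D$ be its union with $D_0$. All in- and out-degrees of $D$ equal $d'$. By $(*)$ applied to mark 1, we also arrange that every probe lies in $D$, with any prescribed directions, with probability at least $1/C$.

### Part (b): choosing the walls

Let $J=K_M$ if $G=K(n,k)$, and $J=K_{M,M}$ if $G=H(n,k)$. The vertices of $J$ are *classes* and its $m=\Theta(M^2)$ edges are *groups*. In the bipartite case each side of $G$ uses the classes on one side of $J$. Distribute the $d'$ colors among the groups as evenly as possible, and let $r_g$ be the number of colors of group $g$.

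We give every vertex a *role* and each of its copies a class, according to the following distribution.

- The roles *source* and *irregular* have probability $\varepsilon$ each. The roles *anchor*, *gadget* and *hub* share the remaining probability equally.
- The class of $v^+$ is uniform and independent of the role.
- The copy $v^-$ gets the same class as $v^+$, unless $v$ is irregular, in which case it gets an independent uniform class.

We realize this distribution exactly in every cluster. Exceptional vertices get no role and a dummy class that belongs to no group. Independently, every arc of $D$ gets a uniformly random *kind*: gadget, pool or spare.

For a group $g=\{\alpha,\beta\}$, let $U_{\alpha\beta}$ consist of the copies $v^+$ of class $\alpha$ and the copies $v^-$ of class $\beta$. It lies in one component of $\hat G$ and has equally many copies on both sides. The *wall* of $g$ is $W_g=U_{\alpha\beta}\cup U_{\beta\alpha}$, and all other copies form the *bulk* of $g$.

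A vertex $v$ is an *entry* if $v^+\in W_g$ and $v^-\notin W_g$. It is an *exit* if $v^-\in W_g$ and $v^+\notin W_g$. The *roots* of $g$ are its entries and the sources of class $\alpha$ or $\beta$. The class of a root $v$ is that of $v^+$.

Let $\rho'=\Theta(\varepsilon d/M)$ be $d$ times the frequency of roots of one class. For an edge $e$ of $G$, put
$$p_g(e)=\begin{cases}q/(2\rho')&\text{if $e$ joins roots of different classes,}\\ qM^2/d&\text{if $e$ joins a root to an anchor of the other class of $g$,}\\0&\text{otherwise.}\end{cases}$$

For an arc $e$ whose copies have classes $\alpha',\beta'$, spread weight 1 equally over the groups containing neither $\alpha'$ nor $\beta'$. Let $x_g(e)=x_g(\alpha',\beta')$ be the share of $g$.

We arrange the following four properties.

**(B1)** Every vertex has the expected number of neighbors of each role and class pair, up to a negligible multiple of $d$. Every probe meets each of the prescriptions of directions, kinds, roles and classes used below with probability at least $1/\kappa$. If only the roles anchor, gadget and hub are prescribed, this probability is at least $M^{-C}$, and for a single edge it is at least $1/(CM)$.

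This follows from part (a) and $(*)$. All claims of linkedness below for sets defined by kinds, roles and classes are instances of (B1).

**(B2)** With $\rho=d'/(3M)$, the degree vector of the pool arcs inside $U_{\alpha\beta}$ differs from $\rho1_{U_{\alpha\beta}}$ by a vector of negligible norm.

This is Lemma 14, checked as for the matching in part (a).

**(B3)** For every group $g$ the following vector has negligible norm. At a copy $v$ of class $\alpha'$ its entry is
$$z_g(v)=r_g1_{v\notin W_g}+\sum_{g'=\{\alpha',\beta'\}}r_{g'}x_g(\alpha',\beta')-\deg(x_g1_D)(v).$$

To check Lemma 14, note that $z_g$ is balanced because the class sizes are exactly equal. We have $z_g(v)=0$ if $\alpha'\in g$, and $\sum_gz_g(v)=0$. The automorphisms of $J$ fixing $\alpha'$ act transitively on the groups avoiding $\alpha'$. So, given $\alpha'$, the expectations of $z_g(v)$ for these groups agree up to $\kappa B$. Each is therefore at most $\kappa B$ in absolute value, which is condition (1).

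By symmetry, $\mathbb Ex_g(e)=1/m$ on arcs without exceptional ends. The first two terms of $z_g(v)$ have the same expectation for all non-exceptional $v$. Hence $\mathbb Ez_g$ is within $\ell_1$-distance $\kappa Bd$ of a constant vector with entries of size at most $\kappa B$. This is condition (2).

**(B4)** For all $g$ and all edges $f$, we have $\sum_ep_g(e)\big(\Lambda(e,f)+\Pr(\tau f=e)\big)\le\theta/(2d)$.

Indeed, $\mathbb Ep_g(e)\le C\varepsilon q/d$. By (2) and the bound on $T$, this function has $\sum c_i^2\le\kappa Bd^{-3}$.

In parts (c)–(e) we fix $g=\{\alpha,\beta\}$ and use only arcs of $D$ inside $U_{\alpha\beta}$ or $U_{\beta\alpha}$. Different groups therefore use different arcs.

### Part (c): connecting the roots

Select every edge $e$ of $G$ independently with probability $p_g(e)$. Selected edges between roots are called *links*. We arrange the following.

- The links form a connected graph on the roots, of maximum degree at most $q$.
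- Every root has at least $2q$ *private* anchors, that is, anchors whose only selected edge leads to this root.
- The set $X$ of selected edges is $\theta$-thin, and $\sum_{e\in X}\Lambda(e,f)\le\theta/d$ for all $f$.

For connectivity, represent the roots of class $\alpha$ by their copies $v^+$ and those of class $\beta$ by their copies $v^-$. Give all edges of $\hat G$ between these copies weight $1/(2\rho')$. By (B1), Lemma 17 applies. A set $S$ is left by no link with probability at most $e^{-q\partial S}$, so we can exclude this for all connected $S$ containing at most half of the roots.

The other requirements follow from Chernoff's bound and (B4). The expected number of links at a root is $(1/2+o(1))q$, and that of its private anchors is $\Omega(qM)$. Any vertex has $O(\varepsilon qd)$ neighbors in $V(X)$ in expectation.

Order the ends of every link arbitrarily as $(u,u')$. Give the link two *slots* at $u$ and one at $u'$, as follows. If a root $u$ needs $t$ slots, list $u$ followed by $t$ of its private anchors. Its slots are the consecutive pairs in this list. They are directed away from $u$ if $u$ is an entry, and towards $u$ if it is a source.

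The links and the edges from roots to their listed anchors form the *template*. The classes $\alpha,\beta$ color it properly.

### Part (d): placing the switches

Order the colors of $g$ cyclically. For each color $i$ and each link $(u,u')$ we have one *task*. Let $(a_1,a_2)$ and $(a_5,a_6)$ be the slots of the link at $u$, and $(a_3,a_4)$ its slot at $u'$. A *gadget* for the task consists of a 6-cycle $(v_1,\dots,v_6)$ and three directed paths in $D$:
$$\begin{aligned}
&(a_1,a_1',\dots,v_1,v_2,\dots,v_4,v_3,\dots,a_2',a_2)&&\text{of color }i,\\
&(a_3,a_3',\dots,v_5,v_6,\dots,a_4',a_4)&&\text{of color }i,\\
&(a_5,a_5',\dots,v_1,v_6,\dots,v_3,v_2,\dots,v_5,v_4,\dots,a_6',a_6)&&\text{of color }i+1.
\end{aligned}$$
All arcs must have kind gadget, all vertices other than the $a_j$ must have role gadget, and the classes must alternate. The nine dotted *connectors* must be internally disjoint from each other and from the named vertices.

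**A random gadget.** We proceed in four steps.

1. Choose each $a_j'$ uniformly among the at least $d/(CM)$ suitable neighbors of $a_j$.
2. Choose a hexagon near $u$, conditioned on having the required directions, kinds, roles and classes, with $v_1$ in the class opposite to $u$.
3. Consider the graph formed by the link, the template edges from $u,u'$ to the $a_j$, the edges $a_ja_j'$ and $uv_1$, and the hexagon. It is properly colored by the classes. For each connector take a shortest path between its ends in this graph, which has at most seven edges. Let the connector be a detour of this path, conditioned on being suitable.
4. Condition on all newly chosen vertices being distinct.

By (B1), each conditioning in steps 1–3 is on an event of probability at least $M^{-C}$. Each piece contains a given new vertex with probability at most $M^Cd^{-c}$, so the event in step 4 has probability $1-o(1)$. Thus the resulting distribution is at most $M^C$ times the unconditioned one.

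By the definition of $\Lambda$, an edge $f$ is used, other than as one of the edges $a_ja_j'$, with probability at most $M^C\sum_e\Lambda(e,f)$. Here $e$ runs over the template edges in step 3.

Each template vertex lies in at most two slots, and each template edge occurs in at most two tasks per color. Draw one gadget for every task. The expected numbers of uses are then bounded as follows:

- $CM/d$ per color for an edge at a template vertex, and hence $C/M$ over all $r_g$ colors;
- $M^C\theta/d$ per color for any other edge;
- $M^C\theta$ per color for a vertex of role gadget.

The last bound follows from the first two and the thinness of the template.

**Avoiding conflicts.** Two gadgets *conflict* if they share an edge, or if they share a vertex of role gadget and their tasks have equal or consecutive colors. For large $C_1$, a fixed gadget conflicts with $O(1/M)$ of the drawn gadgets in expectation.

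Now draw $q$ independent *candidates* for every task, and fix one task. For each candidate of another task, consider the probability that a random gadget for our task conflicts with it. These numbers are independent, each is at most $M^Cd^{-c}$, and their sum has mean $O(q/M)$. So the sum is at most $1/2$, except with probability $e^{-d^{\Omega(1)}}$. In that case, the probability that each of our $q$ candidates conflicts with some candidate of another task is at most $2^{-q}$.

We therefore arrange that every task has a candidate that conflicts with no candidate of another task. We also arrange that, for each $i$, the edges of all candidates for the tasks of colors $i-1$ and $i$ form a $\theta'$-thin set, where $\theta'=M^C\theta$. The required expectations follow from the three bounds above, using (1) for the edges at template vertices. Chernoff's bound applies because $T\le3d^{-2}\log d$.

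Select a conflict-free candidate for each task. In every color each slot is filled exactly once. So in color $i$ we obtain vertex-disjoint directed *root paths*, one starting at each entry and one ending at each source of the wall. Their edges form a $\theta'$-thin set. Every link supplies the three paths of a switch, with $X_1$ and $X_2$ on the root paths of its two ends.

### Part (e): completing the walls

The pool arcs inside $U_{\alpha\beta}$ are $M^C$-linked, with the copies of role hub as hubs. By (B2) and Lemma 15, they have a weighting $x^0=1+o(1)$ with all degrees $\rho$.

Fix a color $i$, and let $U^i_{\alpha\beta}$ be the set of copies in $U_{\alpha\beta}$ not covered by arcs of its root paths. Define $y$ to be $x^0$ on pool arcs with a covered end, $-\rho$ on the root path arcs in $U_{\alpha\beta}$, and zero elsewhere. Then $\deg y$ vanishes at covered copies. At an uncovered copy it equals the weight lost by deleting the covered ones.

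Thinness and (1) give $\|\deg y\|_\infty\le C\theta'd$ and $\|Ty\|_\infty\le C\theta'$. Hence $\|\deg y\|\le C\theta'\log d$ by Lemma 13. No vertex of role hub is covered, so the pool arcs inside $U^i_{\alpha\beta}$ are still $M^C$-linked. For large $C_1$, Lemma 15 gives a weighting $x^i\in[1/2,2]$ of these arcs with all degrees $\rho$. This fixes $C_1$. Do the same for $U_{\beta\alpha}$.

In $U^i=U^i_{\alpha\beta}\cup U^i_{\beta\alpha}$, the copies $v^+$ of sources and $v^-$ of exits are loose. With these as hubs, the pool arcs at them are linked on each of the two halves of $U^i$. So Lemma 18 applies to $x^i/\rho$ with $\gamma=1/\kappa$. Take independent multipliers $\lambda^i$ for the colors $i$ of $g$.

By Lemma 14, we arrange that on each half the degree error of $\lambda^ix^i$ has negligible norm. By McDiarmid's inequality, we also arrange that for every arc $e$,
$$\sum_i\lambda^i(e)x^i(e)/\rho\le Cr_g/\rho\le C/M.$$
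Correct the errors on the linked arcs by Lemma 15, and divide by $\rho$. This gives fractional perfect matchings $w^i$ of $U^i$, supported where $\lambda^i>0$, with $\sum_iw^i\le1/q$. On each half they satisfy the hypotheses of Lemma 17.

Independently offer every pool arc $e$ to at most one color, namely to $i$ with probability $qw^i(e)$. Suppose that the arcs offered to $i$ contain no perfect matching of one half of $U^i$. By Hall's theorem there is then a set $S$ in this half, with more copies on one side than on the other, such that no offered arc leaves $S$ from its larger side. The complement of $S$ has the same property, so we may assume that $S$ contains at most half of the copies. By passing to a component, we may assume that $S$ is connected.

As $w^i$ has all degrees 1, the edges leaving $S$ from its larger side have weight at least $\partial S/2$. None of them is offered to $i$ with probability at most $e^{-q\partial S/2}$. By Lemmas 9 and 17, we can exclude all these events.

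Thus the colors of $g$ receive edge-disjoint perfect matchings of the sets $U^i$. Together with the root paths, each color now has perfect matchings of $U_{\alpha\beta}$ and $U_{\beta\alpha}$. By Lemma 18, each directed cycle formed by these arcs meets a root path of that color.

### Part (f): dividing the remaining arcs among the groups

Let $E$ be the set of arcs of $D$ not used in any wall. For each group $g'=\{\alpha',\beta'\}$, every copy of class $\alpha'$ has lost exactly $r_{g'}$ arcs to class $\beta'$. Put $b_g=r_g$ on the bulk of $g$ and $b_g=0$ on its wall. Then
$$\sum_gb_g=\deg1_E,\qquad b_g-\deg(x_g1_E)=z_g,$$
and $z_g$ has negligible norm by (B3). All spare arcs lie in $E$.

Choose disjoint groups $g_1,g_2$. Apply Lemma 16 to the functions $x_g$ for the other groups, with $x_*=x_{g_1}+x_{g_2}$ as the last function and $b_{g_1}+b_{g_2}$ as its degree vector.

For group $g$ take $U_g$ to be its bulk. As hubs take the copies of role hub whose class lies in none of $g,g_1,g_2$. The spare arcs from $U_g$ to these hubs are linked, and $x_g,x_*\ge1/m$ on them. We obtain sets $D_g$ of arcs with degree vectors $b_g$ for $g\ne g_1,g_2$, and a remainder $E_*$.

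Apply Lemma 16 again to $E_*$, with the two functions $\xi=x_{g_1}/x_*$ and $1-\xi$. Let $U$ be the set of copies outside $W_{g_1}\cup W_{g_2}$. Then $\xi=1/2$ inside $U$, and $\xi\in\{0,1\}$ on all other arcs. The degree error vanishes outside $U$ and equals
$$z_{g_1}-\deg\big(\xi(1_{E_*}-x_*)\big).$$
By conclusion (1) of the first application, the spare arcs of $E_*$ inside $U$ are $M^C$-linked. By its conclusion (2), the norm of the error is small enough, provided that the first application uses a sufficiently large polylogarithmic $\kappa$. So we also obtain $D_{g_1}$ and $D_{g_2}$.

For each $g$, the loose copies of its bulk are the copies $v^-$ of entries and $v^+$ of exits. With these as hubs, the spare arcs at them inside the bulk are linked, and $x_g\ge1/m$ on these arcs. By conclusion (1), used in both applications, we may assume that $D_g$ contains a set $F$ of such arcs that is linked on the bulk.

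### Part (g): dividing each bulk among its colors

Fix $g$. Lemma 18 applies to the weighting $1/r_g$ on $D_g$, with a polylogarithmic $L$. Let $m'$ be a sufficiently large power of $\lceil\log d\rceil$. Write $r_g=r^1+\dots+r^{m'}$ with summands as equal as possible. Take independent multipliers $\lambda_1,\dots,\lambda_{m'}$, and put $x_j=(r^j/r_g)\lambda_j$.

By Lemma 14, we arrange that $\deg x_j$ differs from the constant $r^j$ on the bulk by a vector of negligible norm. By McDiarmid's inequality, we also arrange
$$\Big|\sum_jx_j(e)-1\Big|\le\eta:=\frac{CL\log^2d}{\sqrt{m'}}\qquad(e\in D_g).$$
Divide each $x_j$ by $\sum_jx_j$. The degree errors now have norm at most $C\eta L/m'$, and they sum to zero. By Lemma 15 they are corrected by functions $y_j$ on $F$. For large $m'$ these satisfy $|y_j|\le1/(100m')$.

The average $\bar y$ of the $y_j$ has degree vector zero. So adding $y_j-\bar y$ to the $j$th function gives functions that sum to 1 and have exactly the required degrees. The $j$th function is at least $1/(4m')$ on $F$, and it is supported where $\lambda_j>0$.

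Lemma 16 now partitions $D_g$ into $r^j$-regular bipartite graphs on the bulk, for $j=1,\dots,m'$. By König's theorem each of them splits into perfect matchings of the bulk. Give one matching to each color of $g$. By Lemma 18, none of these matchings contains a directed cycle of $G$.

### Part (h): conclusion

For each color $i$, its arcs in the wall and in the bulk form a perfect matching of $\hat G$ inside $D$, and hence a 2-factor $F_i$ of $G$. These $d'$ 2-factors partition $D$.

Consider a directed cycle of $F_i$. By part (g), it does not consist of bulk arcs only. If it uses both bulk and wall arcs, then it passes from a bulk arc to a wall arc at an entry, where a root path starts. If it uses only wall arcs, it meets a root path by part (e). So every cycle of $F_i$ contains a root path.

The links form a connected graph on the roots, and every link gives a switch for $F_i$ between the root paths of its ends. All switches are edge-disjoint by part (d). Hence the graph in Lemma 8 is connected for every $i$. ∎
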